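\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Imag}{\operatorname{Im}}

\begin{document}

\title[Conformal tetrahedra and the simplex bound for coverings]{Conformal tetrahedra and the simplex bound for ball coverings in hyperbolic and spherical 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the simplex bound for coverings of hyperbolic 3-space by congruent balls of any radius, a conjecture going back to L.~Fejes T\'oth and Coxeter. In particular, such a covering has density greater than $1.2799\ldots$, the density of the regular horoball covering. The proof extends the dual characterization of conformal tetrahedra of He, Hu and Lei to a monotone correspondence between lengths and angles, and uses it to compare an arbitrary tetrahedron with a conformal one. We also prove the simplex bound in the 3-sphere for radii up to $\pi/4$. It follows that the 600-cell gives the unique optimal covering of the 3-sphere by 120 congruent balls.
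\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Regular simplices govern the classical density estimates for packings and coverings by congruent balls. L.~Fejes T\'oth proved such estimates on surfaces of constant curvature. He and Coxeter \cite{FT53,Cox54} proposed their analogues in the 3-dimensional spaces of constant curvature; see also \cite{FT64}. Two predictions stand out. The 600-cell should give both the best packing and the best covering of $\Sp^3$ by 120 balls. In $\HH^3$, the horoballs associated with the honeycomb of regular ideal tetrahedra should give the extreme densities, $0.853\ldots$ for packings and $1.2799\ldots$ for coverings.

The packing half of this program was completed by B\"or\"oczky and Florian \cite{BF64} and B\"or\"oczky \cite{Bor78}. For coverings, Coxeter, Few and Rogers \cite{CFR59} proved the simplex bound in Euclidean space. On $\Sp^3$, optimal coverings are known for a few small numbers of balls, such as eight \cite{DLMZ00} and six \cite{BW03}. We refer to \cite{BW03,Bor04} for the conjectured bound on spheres. To the best of our knowledge, the simplex bound for coverings has remained open in $\HH^3$ and $\Sp^3$, and so has the optimality of the 600-cell covering.

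The conjecture reduces to a lower bound for the sum of the solid angles of a tetrahedron divided by its volume. Both quantities can tend to zero while the circumradius stays fixed, so they cannot be estimated separately. In Euclidean space the volume is a determinant that also divides each solid angle, and the argument of \cite{CFR59} rests on this cancellation. In curved space the volume is transcendental and the cancellation is lost.

Our starting point comes from the rigidity theory of sphere packings, initiated by Cooper and Rivin \cite{CR96}. A tetrahedron is \emph{conformal} if its edge lengths have the form $\ell_{ij}=r_i+r_j$. He, Hu and Lei \cite{HHL26} showed that this holds exactly when the three sums of opposite dihedral angles agree. The total solid angle of a conformal tetrahedron is therefore an affine function of one angle, which can be computed from the radii. We show that every hyperbolic tetrahedron can be replaced by a conformal one without increasing the ratio in question, and then use this explicit description to pass to the regular tetrahedron.

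\subsection{Main results}

For a compact convex polyhedron $C$ in $\HH^3$ or $\Sp^3$, let $S(C)$ be the sum of its solid angles. Let $B_R$ be a ball of radius $R$, and let $\Delta_R$ be the regular tetrahedron of circumradius $R$. Given a locally finite covering by balls of radius $R$, its \emph{density} in a Delaunay cell $C$ of the set of centers is
\[
\frac{\Vol B_R}{4\pi}\cdot\frac{S(C)}{\Vol C}.
\]
This is the total volume of the sectors that the vertex cones of $C$ cut from the balls, per unit volume of $C$. The \emph{simplex bound} is the value of this expression for $C=\Delta_R$, and we denote it by $\tau(R)$.

\subsubsection{Coverings in hyperbolic background geometry}
Let $v_3=1.01494\ldots$ be the volume of the regular ideal tetrahedron, and put
\[
\tau_\infty:=\frac{3\sqrt3}{4v_3}=1.2799\ldots.
\]

\begin{theorem}\label{mainH}
For every $R>0$, a locally finite covering of $\HH^3$ by balls of radius $R$ has density at least $\tau(R)$ in each Delaunay cell. Moreover, $\tau(R)>\tau_\infty$, and $\tau(R)\to\tau_\infty$ as $R\to\infty$.
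\end{theorem}

Global densities in $\HH^3$ depend on the exhaustion used to define them, which is the reason for the cellwise statement. In quotients of finite volume there is no such ambiguity. The balls and horoballs in the next result need not embed in the quotient.

\begin{corollary}\label{manifold}
Let $M=\HH^3/\Gamma$ be a hyperbolic 3-manifold of finite volume.
\begin{enumerate}[1.]
\item If $M$ is closed and is covered by $N$ metric balls of radius $R$, then
\[
N\Vol B_R\ge\tau(R)\Vol M>\tau_\infty\Vol M.
\]
\item If $M$ has cusps, choose a horoball $H_k$ for each cusp, with stabilizer $\Gamma_k$. If the images of the $H_k$ cover $M$, then
\[
\sum_k\Vol(H_k/\Gamma_k)\ge\tau_\infty\Vol M.
\]
Equality is attained for the figure-eight knot complement.
\end{enumerate}
\end{corollary}

Theorem \ref{mainH} is deduced from an inequality that involves only the total edge length.

\begin{theorem}\label{tetra}
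Let $\Delta\subset\HH^3$ be a compact tetrahedron, and let $\Delta_0$ be the regular tetrahedron with the same total edge length. Then
\[
\frac{S(\Delta)}{\Vol\Delta}\ge\frac{S(\Delta_0)}{\Vol\Delta_0},
\]
with equality only if $\Delta$ is regular.
\end{theorem}

The tool behind Theorem \ref{tetra} is the following form of the duality between lengths and angles. Let $p_i$ be the semiperimeter of the face opposite the $i$-th vertex, and let $\alpha_i$ be the solid angle at that vertex. Let $q_1,q_2,q_3$ be the semiperimeters of the three 4-cycles of edges, and put $q_0=0$. Define
\begin{equation}\label{Wdef}
W(s):=\prod_{i=1}^4\sinh(s-p_i)-\prod_{j=0}^3\sinh(s-q_j),
\end{equation}
and let $D:=\sqrt{|\det(\cosh\ell_{ij})|}$.

\begin{theorem}\label{dual}
For every compact hyperbolic tetrahedron, $W$ is positive on $\R$, and
\[
\frac D4\int_0^{p_i}\frac{ds}{W(s)}=\frac{\alpha_i}2,\qquad
\frac D4\int_0^{q_j}\frac{ds}{W(s)}=\Theta_j
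\]
for $1\le i\le4$ and $1\le j\le3$. Here $\Theta_j$ is half the sum of the dihedral angles along the $j$-th 4-cycle.
\end{theorem}

\begin{remark}
A tetrahedron is conformal exactly when $q_1=q_2=q_3$. By Theorem \ref{dual}, this happens exactly when $\Theta_1=\Theta_2=\Theta_3$, which is the compact hyperbolic case of \cite[Corollary 1.3]{HHL26}.

The eight numbers $p_i,q_j$ and their angular counterparts are familiar from the volume formulas of Cho--Kim \cite{CK99}, Murakami--Yano \cite{MY05} and Murakami--Ushijima \cite{MU05}, and from the Regge symmetry \cite{AI19}. Theorem \ref{dual} is essentially a real form of Rudenko's projective equivalence between lengths and angles \cite{Rud22}. Similarly, the volume formula in Proposition \ref{volume} is the integral of Derevnin and Mednykh \cite{DM05} in a different variable. We prove both in the form we need. What we believe to be new is that in these variables the solid angles and the volume, once divided by $D$, are monotone in opposite directions under symmetrization.
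\end{remark}

\subsubsection{Coverings in spherical background geometry}

\begin{theorem}\label{mainS}
For $0<R\le\pi/4$, a covering of $\Sp^3$ by $N$ balls of radius $R$ has density at least $\tau(R)$ in each Delaunay cell. Consequently,
\[
N\ge\frac\pi2\cdot\frac{S(\Delta_R)}{\Vol\Delta_R}.
\]
\end{theorem}

\begin{corollary}\label{600}
If $120$ balls of radius $R$ cover $\Sp^3$, then
\[
R\ge R_0:=\arccos\tfrac12\sqrt{1+3\cos(\pi/5)}=22.238\ldots^\circ.
\]
Equality holds only when the centers are the vertices of a regular 600-cell, and such balls of radius $R_0$ do cover $\Sp^3$.
\end{corollary}

\begin{remark}
On the sphere, symmetrization moves the normalized volume in the unfavorable direction. The proof of Theorem \ref{mainS} therefore does not use Theorem \ref{dual}. It refines the averaging of \cite{CFR59}, and estimates the conformal and non-conformal parts of the Gram matrix separately. We do not prove the spherical bound for $R>\pi/4$, where its value is less than $17$. We also make no claim in dimensions above three.
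\end{remark}

\textbf{Organization.} Section \ref{prelim} collects facts about tetrahedra and Delaunay cells. Theorem \ref{dual} is proved in Section \ref{secdual}, and the volume formula in Section \ref{secvol}. Section \ref{secconf} introduces the conformalization of a tetrahedron and contains the proof of Theorem \ref{tetra}. Theorem \ref{mainH} and Corollary \ref{manifold} are proved in Section \ref{secH}, and Theorem \ref{mainS} and Corollary \ref{600} in Section \ref{secS}.

\section{Preliminaries}\label{prelim}

This section fixes the notation and recalls the standard results that we use. Tetrahedra are non-degenerate, and they are compact unless called ideal.

\begin{enumerate}
\item $v_1,\dots,v_4$: the vertices of a tetrahedron $\Delta$, regarded as vectors in $\R^{3,1}$ or $\R^4$. The letter $v_3$ in the formula for $\tau_\infty$ always means the volume constant.
\item $\ell_{ij}$, $\theta_{ij}$: the length of the edge $v_iv_j$ and the dihedral angle at this same edge.
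\item $L:=\sum_{i<j}\ell_{ij}$: the total edge length.
\item $\alpha_i=\sum_{j\ne i}\theta_{ij}-\pi$: the solid angle at $v_i$. Thus $S(\Delta)=2\sum_{i<j}\theta_{ij}-4\pi$.
\item $G$: the Gram matrix of the vertices, and $D:=\sqrt{|\det G|}$.
\item $s_{ij}:=\sinh\ell_{ij}$ and $c_{ij}:=\cosh\ell_{ij}$.
\end{enumerate}

\subsection{Solid angles and volume}
Let $u_2,u_3,u_4\in\R^3$ be independent unit vectors, and put $\gamma_{jk}=u_j\cdot u_k$ and $d=|\det(u_2,u_3,u_4)|$. The area $\Omega$ of the spherical triangle that they span is given by Euler's formula
\begin{equation}\label{euler}
d\cot(\Omega/2)=1+\gamma_{23}+\gamma_{24}+\gamma_{34}.
\end{equation}
Expanding the Gram determinant $d^2$ also gives
\begin{equation}\label{euler2}
d^2+(1+\gamma_{23}+\gamma_{24}+\gamma_{34})^2=2(1+\gamma_{23})(1+\gamma_{24})(1+\gamma_{34}).
\end{equation}
For the unit edge directions at the vertex $v_1$ of a hyperbolic tetrahedron, we have
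\begin{equation}\label{cosine}
s_{1j}s_{1k}\gamma_{jk}=c_{1j}c_{1k}-c_{jk},\qquad D=s_{12}s_{13}s_{14}\,d.
\end{equation}

In curvature $\kappa=\pm1$, the Schl\"afli formula \cite{Mil94} reads
\begin{equation}\label{schlafli}
d\Vol\Delta=\frac\kappa2\sum_{i<j}\ell_{ij}\,d\theta_{ij}.
\end{equation}

\subsection{Conformal and regular tetrahedra}
For $r=(r_1,\dots,r_4)\in(0,\infty)^4$, put
\[
Q(r):=\Big(\sum_i\coth r_i\Big)^2-2\sum_i\coth^2r_i+4.
\]

\begin{lemma}[{see \cite[Lemma 2.1 and Corollary 1.3]{HHL26}}]\label{conformal}
A hyperbolic tetrahedron with edge lengths $r_i+r_j$ exists if and only if $Q(r)>0$. In such a tetrahedron,
\[
\theta_{12}+\theta_{34}=\theta_{13}+\theta_{24}=\theta_{14}+\theta_{23}.
\]
\end{lemma}

Consider a regular tetrahedron with edge length $\ell$, dihedral angle $\theta$ and solid angle $\alpha=3\theta-\pi$. Put $c=\cosh\ell$ in $\HH^3$ and $c=\cos\ell$ in $\Sp^3$. Then
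\begin{equation}\label{regular}
\cos\theta=\frac c{1+2c},\qquad d\Vol=\kappa\,\ell\,d\alpha.
\end{equation}
Its circumradius $R$ satisfies $1+3c=4\cosh^2R$ in $\HH^3$ and $1+3c=4\cos^2R$ in $\Sp^3$.

\begin{lemma}\label{monotone}
In both geometries, $S(\Delta_R)/\Vol\Delta_R$ is strictly decreasing in $R$.
\end{lemma}

\begin{proof}
In $\HH^3$, the angle $\alpha$ decreases and the volume increases. In $\Sp^3$, the angle $\alpha$ increases with $\ell$, and integrating \eqref{regular} gives $\Vol\Delta_R<\ell\alpha$. Hence $\Vol\Delta_R/\alpha$ has positive derivative with respect to $\alpha$.
\end{proof}

\subsection{Delaunay cells}\label{delaunay}
Suppose that a locally finite family of balls of radius $R$ covers $\HH^3$, or covers $\Sp^3$ with $R<\pi/2$. To each vertex of the Voronoi decomposition of the centers, associate the convex hull of the centers nearest to it. These are the \emph{Delaunay cells}, and they tile the space face to face; see \cite{Bor04,DeB18}. Each Voronoi vertex is covered, so each cell is inscribed in a sphere of radius at most $R$.

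A cell can be triangulated without new vertices, and both $S$ and $\Vol$ are additive under such a triangulation. Hence the simplex bound in every cell follows from the inequality
\begin{equation}\label{goal}
\frac{S(\Delta)}{\Vol\Delta}\ge\frac{S(\Delta_R)}{\Vol\Delta_R}
\end{equation}
for tetrahedra $\Delta$ inscribed in a sphere of radius at most $R$.

\section{Dual correspondence of lengths and angles for hyperbolic tetrahedra}\label{secdual}

The aim of this section is to prove Theorem \ref{dual}. We number the 4-cycles so that
\[
2q_1=L-\ell_{12}-\ell_{34},\quad 2q_2=L-\ell_{13}-\ell_{24},\quad 2q_3=L-\ell_{14}-\ell_{23}.
\]
Put $\sigma_i:=L-2p_i=\sum_{j\ne i}\ell_{ij}$. Then $\sum_ip_i=\sum_jq_j=L$. For a tetrahedron,
\begin{equation}\label{order}
0<p_i<q_j\qquad(1\le i\le4,\ 1\le j\le3),
\end{equation}
since, for example, $q_1-p_1=\frac12(\ell_{13}+\ell_{14}-\ell_{34})$. The three numbers $q_j-p_i$ are the tangent lengths from $v_i$ to the incircles of the three faces at $v_i$.

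The definitions of $p_i$, $q_j$ and $W$ make sense for any six real numbers $\ell=(\ell_{ij})$. We use the expansion
\begin{equation}\label{expand}
8\prod_{i=1}^4\sinh x_i=\cosh X-\sum_{i=1}^4\cosh(X-2x_i)+\sum_{k=2}^4\cosh(2x_1+2x_k-X),
\end{equation}
where $X=\sum x_i$. Applied to both products in \eqref{Wdef}, it gives
\begin{equation}\label{Wexp}
8W(s)=\sum_{j=0}^3\cosh(2s-L+2q_j)-\sum_{i=1}^4\cosh(2s-\sigma_i)+\text{const}.
\end{equation}
Thus $W(s)=w_+e^{2s}+w_0+w_-e^{-2s}$ is a quadratic form in $(e^s,e^{-s})$. Its polar form
\[
W(s,t):=w_+e^{s+t}+w_0\cosh(t-s)+w_-e^{-s-t}
\]
satisfies
\begin{equation}\label{disc}
W(s)W(t)-W(s,t)^2=(4w_+w_--w_0^2)\sinh^2(t-s).
\end{equation}
Define
\[
E(\ell):=\sinh\sigma_1-s_{12}c_{34}-s_{13}c_{24}-s_{14}c_{23}.
\]

\begin{lemma}\label{polar}
For any six real numbers $\ell$, we have
\[
4W(0,p_1)=E(\ell)\sinh p_1,\qquad 4W(p_2,q_1)=-E(\ell')\sinh(q_1-p_2),
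\]
where $\ell'$ is obtained from $\ell$ by changing the signs of $\ell_{13},\ell_{14},\ell_{23},\ell_{24}$.
\end{lemma}

\begin{proof}
We have $W(0,t)=W(0)\cosh t+\frac12W'(0)\sinh t$ and $W(0)=\prod\sinh p_i$. The first identity therefore amounts to
\begin{equation}\label{claim}
4\cosh p_1\sinh p_2\sinh p_3\sinh p_4+2W'(0)=E(\ell).
\end{equation}
Below, $\sum'$ runs over the three pairs $(1k,mn)$ of opposite edges, for which $p_1+p_k-p_m-p_n=\ell_{mn}-\ell_{1k}$. Differentiating \eqref{expand} in $x_1$ and \eqref{Wexp} in $s$ gives
\begin{align*}
8\cosh p_1\prod_{k\ge2}\sinh p_k&=\sinh L+\sinh\sigma_1-\sum_{k\ge2}\sinh\sigma_k+{\sum}'\sinh(\ell_{mn}-\ell_{1k}),\\
4W'(0)&=-\sinh L+\sum_{i}\sinh\sigma_i-{\sum}'\sinh(\ell_{mn}+\ell_{1k}).
\end{align*}
Adding these two lines proves \eqref{claim}.

The semiperimeters of $\ell'$ are obtained by subtracting $q_1$ from $(p_2,p_1,p_4,p_3)$ and from $(q_1,q_0,q_3,q_2)$. Hence the function attached to $\ell'$ is $s\mapsto W(s+q_1)$. The first identity for $\ell'$ is then the second identity for $\ell$.
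\end{proof}

From now on, $\ell$ is the list of edge lengths of a hyperbolic tetrahedron. By \eqref{cosine} and the addition formula for $\sinh\sigma_1$,
\begin{equation}\label{Egamma}
\begin{aligned}
E(\ell)&=s_{12}s_{13}s_{14}(1+\gamma_{23}+\gamma_{24}+\gamma_{34}),\\
E(\ell')&=s_{12}s_{13}s_{14}(1-\gamma_{23}-\gamma_{24}+\gamma_{34}).
\end{aligned}
\end{equation}

\begin{lemma}\label{definite}
We have $4w_+w_--w_0^2=D^2/16$ and $w_\pm>0$. In particular, $W>0$ on $\R$.
\end{lemma}

\begin{proof}
By \eqref{cosine}, $s_{13}s_{14}(1+\gamma_{34})=2\sinh p_2\sinh(q_1-p_1)$, and similarly for $\gamma_{24}$ and $\gamma_{23}$. So \eqref{euler2} and \eqref{Egamma} give
\[
D^2+E(\ell)^2=16\prod_{k=2}^4\sinh p_k\prod_{j=1}^3\sinh(q_j-p_1)=\frac{16\,W(0)W(p_1)}{\sinh^2p_1}.
\]
Comparing with \eqref{disc} and Lemma \ref{polar} proves the first assertion. The form is thus definite, and it is positive because $W(0)>0$.
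\end{proof}

Define $\omega\in(0,\pi)$ by $2\sqrt{w_+w_-}\,e^{i\omega}=w_0+iD/4$, and put
\[
\xi(s):=\sqrt{w_+}\,e^{s+i\omega}+\sqrt{w_-}\,e^{-s},\qquad\beta(s):=\arg\xi(s)\in(0,\omega).
\]
Multiplying out gives
\begin{equation}\label{xi}
\xi(t)\overline{\xi(s)}=W(s,t)+\tfrac i4D\sinh(t-s).
\end{equation}
It follows that $|\xi|^2=W$ and $\beta'=D/(4W)$.

\begin{proof}[Proof of Theorem \ref{dual}]
Positivity is Lemma \ref{definite}. By \eqref{xi}, Lemma \ref{polar}, \eqref{Egamma} and \eqref{euler},
\[
\cot\big(\beta(p_1)-\beta(0)\big)=\frac{E(\ell)}D=\cot\frac{\alpha_1}2.
\]
Both angles lie in $(0,\pi)$, so they are equal. Relabeling the vertices gives $\beta(p_i)-\beta(0)=\alpha_i/2$ for every $i$.

The triangles $(u_2,u_3,u_4)$ and $(-u_2,u_3,u_4)$ together form a lune of angle $\theta_{12}$. The second one therefore has area $2\theta_{12}-\alpha_1$. The same formulas now give
\[
\cot\big(\beta(q_1)-\beta(p_2)\big)=-\frac{E(\ell')}D=-\cot\Big(\theta_{12}-\frac{\alpha_1}2\Big).
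\]
Since $q_1>p_2$, we get $\beta(q_1)-\beta(p_2)=\pi-\theta_{12}+\alpha_1/2$. Thus
\[
\beta(q_1)-\beta(0)=\pi-\theta_{12}+\tfrac12(\alpha_1+\alpha_2)=\tfrac12(\theta_{13}+\theta_{14}+\theta_{23}+\theta_{24})=\Theta_1.
\]
The other two 4-cycles are obtained by relabeling.
\end{proof}

\section{Volume of hyperbolic tetrahedra}\label{secvol}

Here we write the volume in terms of $p_i$ and $q_j$, and derive an upper bound for $\Vol\Delta/D$. Put
\[
F(s):=\prod_{i=1}^4\cosh(s-p_i),\qquad H(s):=\prod_{j=0}^3\cosh(s-q_j).
\]

\begin{prop}\label{volume}
For every hyperbolic tetrahedron,
\begin{equation}\label{volformula}
\Vol\Delta=\frac D8\int_{-\infty}^{\infty}\int_0^1\frac{dt\,ds}{(1-t)F(s)+tH(s)}.
\end{equation}
\end{prop}

\begin{proof}
Evaluating \eqref{Wdef} at $s+i\pi/2$ shows that
\[
H(s)-F(s)=w_+e^{2s}-w_0+w_-e^{-2s}=|\xi'(s)|^2.
\]
Let $\zeta=\arg\xi'(s)$. As $s$ runs through $\R$, the angle $\zeta$ decreases from $\pi$ to $\omega$, with $d\zeta/ds=-D/(4(H-F))$. The inner integral in \eqref{volformula} equals $\log(H/F)/(H-F)$. So the right side of \eqref{volformula} is
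\[
I:=\frac12\int_\omega^\pi\log\frac HF\,d\zeta.
\]

Differentiating \eqref{xi} gives, for any real $a$,
\[
|\xi'(s)|\,|\xi(a)|\sin(\zeta-\beta(a))=\tfrac14D\cosh(s-a).
\]
By \eqref{Wdef}, both $\prod_iW(p_i)$ and $\prod_{j=0}^3W(q_j)$ equal $\prod_{i,j}\sinh(q_j-p_i)$. Therefore
\[
\log\frac HF=\sum_{j=0}^3\log\sin(\zeta-\beta(q_j))-\sum_{i=1}^4\log\sin(\zeta-\beta(p_i)).
\]
The right side is smooth for $\zeta\in[\omega,\pi]$. It vanishes at both endpoints, because $\sum p_i=\sum q_j$ implies $H/F\to1$ as $s\to\pm\infty$.

Now vary the tetrahedron. The motion of the endpoint $\omega$ does not contribute to $dI$. For $b=\beta(a)$, the definition of $\xi$ gives
\[
\frac\partial{\partial b}\int_\omega^\pi\log\sin(\zeta-b)\,d\zeta=\log\frac{\sin(\omega-b)}{\sin b}=-2a+\frac12\log\frac{w_-}{w_+}.
\]
By Theorem \ref{dual}, $\sum_j\beta(q_j)-\sum_i\beta(p_i)=\sum_j\Theta_j-\frac12S(\Delta)=2\pi$ is constant. So the terms containing $\log(w_-/w_+)$ cancel, and
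\[
dI=\sum_ip_i\,d\beta(p_i)-\sum_jq_j\,d\beta(q_j)=\frac12\sum_{i=1}^4p_i\,d\alpha_i-\sum_{j=1}^3q_j\,d\Theta_j.
\]
In the last expression, the coefficient of $d\theta_{12}$ is $\frac12(p_1+p_2-q_2-q_3)=-\frac12\ell_{12}$, and likewise for the other edges. Hence $dI=d\Vol\Delta$ by \eqref{schlafli}.

The space of tetrahedra is connected, so $I-\Vol\Delta$ is constant. Since $\log\cosh$ is convex, both $F$ and $H$ are at least $\cosh^4(s-L/4)$. The double integral in \eqref{volformula} is thus at most $4/3$. Letting $\Delta$ shrink to a point shows that the constant is zero.
\end{proof}

In the rest of the hyperbolic argument, $\Delta_0$ denotes the regular tetrahedron with edge length $L/6$, and $D_0:=D(\Delta_0)$. Its semiperimeters are $p_i=L/4$ and $q_1=q_2=q_3=L/3$.

\begin{corollary}\label{volbound}
We have $\Vol\Delta/D\le\Vol\Delta_0/D_0$, with equality only if $\Delta$ is regular.
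\end{corollary}

\begin{proof}
By the strict convexity of $\log\cosh$,
\[
F(s)\ge\cosh^4(s-L/4),\qquad H(s)\ge\cosh s\,\cosh^3(s-L/3).
\]
The right sides are the functions $F$ and $H$ of $\Delta_0$, so the inequality follows from \eqref{volformula}. Equality forces $p_1=\dots=p_4$ and $q_1=q_2=q_3$. These numbers determine the edge lengths, as in $\ell_{12}=p_3+p_4-q_1$.
\end{proof}

\section{Conformalization of hyperbolic tetrahedra}\label{secconf}

In this section we bound $S(\Delta)/D$ from below in two steps, first passing to a conformal tetrahedron and then to the regular one. Put
\[
q:=L/3,\qquad r_i:=q-p_i.
\]
Thus $r_i$ is the average of the three tangent lengths at $v_i$, and $r_i>0$ by \eqref{order}. Also $\sum r_i=q$. The lengths $r_i+r_j$ have the same face semiperimeters $p_i$ as $\Delta$, while all three of their 4-cycles have semiperimeter $q$. Their function \eqref{Wdef} is
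\[
W^c(s)=\prod_{i=1}^4\sinh(s-p_i)+\sinh s\,\sinh^3(q-s).
\]
Write $\sigma:=\sum_i\coth r_i$ and $\Pi:=\prod_i\sinh r_i$.

\begin{lemma}\label{Wc}
For $s<q$ and $u=\coth(q-s)$, we have
\[
W^c(s)=\Pi\,\sinh^2(q-s)\Big[\Big(u-\frac\sigma2\Big)^2+\frac{Q(r)}4\Big].
\]
\end{lemma}

\begin{proof}
By \eqref{Wexp}, $W^c$ is a quadratic form in $\cosh(q-s)$ and $\sinh(q-s)$. So $W^c(s)/\sinh^2(q-s)$ is a polynomial $P(u)$ of degree at most two. Dividing the definition of $W^c$ by $\sinh^4(q-s)$ gives
\[
(u^2-1)P(u)=\Pi\prod_i(u-\coth r_i)+u\sinh q-\cosh q.
\]
Comparing the coefficients of $u^4$, $u^3$ and $u^2$, we obtain
\[
P(u)=\Pi\Big(u^2-\sigma u+1+\sum_{i<j}\coth r_i\coth r_j\Big),
\]
which is the stated expression.
\end{proof}

\begin{prop}\label{step1}
There is a conformal hyperbolic tetrahedron $\Delta^c$ with edge lengths $r_i+r_j$. Its solid angles $\alpha_i^c$ and the number $D^c:=D(\Delta^c)$ satisfy
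\[
\frac{\alpha_i}D\ge\frac{\alpha_i^c}{D^c}\qquad(1\le i\le4).
\]
\end{prop}

\begin{proof}
For $0\le s\le\max p_i$, the three numbers $q_j-s$ are positive by \eqref{order}. Since $\log\sinh$ is concave, $\prod_{j=1}^3\sinh(q_j-s)\le\sinh^3(q-s)$. Hence
\begin{equation}\label{compare}
0<W(s)\le W^c(s)\qquad(0\le s\le\max p_i).
\end{equation}

On this interval, $u=\coth(q-s)$ runs from $\coth q$ to $\max\coth r_i$. Suppose that $Q(r)\le0$. Then $\sigma^2<2\sum\coth^2r_i\le2\sigma\max\coth r_i$. Also $\sigma>4\coth q$, because $r_i<q$. So $u$ takes the value $\sigma/2$ on the interval, and there $W^c\le0$ by Lemma \ref{Wc}. This contradicts \eqref{compare}.

Thus $Q(r)>0$, and $\Delta^c$ exists by Lemma \ref{conformal}. The inequality follows from \eqref{compare} and Theorem \ref{dual}, since $\Delta$ and $\Delta^c$ have the same $p_i$.
\end{proof}

We call $\Delta^c$ the \emph{conformalization} of $\Delta$. It has the same total edge length as $\Delta$.

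\begin{prop}\label{step2}
We have $S(\Delta^c)\ge S(\Delta_0)$ and $D^c\le D_0$.
\end{prop}

\begin{proof}
By Lemma \ref{conformal}, the three sums of opposite dihedral angles of $\Delta^c$ have a common value $\Sigma$. Therefore
\begin{equation}\label{SSigma}
S(\Delta^c)=6\Sigma-4\pi,
\end{equation}
and each $\Theta_j$ equals $\Sigma$.

As a quadratic form in $\cosh(q-s)$ and $\sinh(q-s)$, the function $W^c$ has determinant $4w_+w_--w_0^2$. By Lemma \ref{Wc} this determinant is $\Pi^2Q(r)/4$, so Lemma \ref{definite} gives $D^c=2\Pi\sqrt{Q(r)}$. We apply Theorem \ref{dual} and substitute $u=\coth(q-s)$ to obtain
\[
\Sigma=\frac{\sqrt{Q(r)}}2\int_{\coth q}^\infty\frac{du}{(u-\sigma/2)^2+Q(r)/4}
=\pi-\arctan\frac{\sqrt{Q(r)}}{\sigma-2\coth q}.
\]

By the Cauchy--Schwarz inequality, $Q(r)\le\sigma^2/2+4$. By the convexity of $\coth$, we have $\sigma\ge4\coth(q/4)$. Both inequalities are equalities for $\Delta_0$. Finally,
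\[
\frac{\sigma^2/2+4}{(\sigma-2\coth q)^2}
\]
is decreasing for $\sigma>2\coth q$. Hence $\Sigma\ge\Sigma_0>\pi/2$, where $\Sigma_0$ is the value for $\Delta_0$. Together with \eqref{SSigma}, this proves the first assertion.

Taking $s=0$ and $t=q$ in \eqref{xi} gives
\[
D^c\sinh q=4\sin\Sigma\,\sqrt{W^c(0)W^c(q)}=4\sin\Sigma\,\Big(\prod_i\sinh(q-r_i)\sinh r_i\Big)^{1/2}.
\]
Here $\sin\Sigma\le\sin\Sigma_0$. By the concavity of $\log\sinh$, the product is largest when all $r_i$ equal $q/4$. Hence $D^c\le D_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tetra}]
Propositions \ref{step1} and \ref{step2} give
\[
\frac{S(\Delta)}D\ge\frac{S(\Delta^c)}{D^c}\ge\frac{S(\Delta_0)}{D_0}.
\]
Dividing by the inequality of Corollary \ref{volbound} proves the theorem, including the case of equality.
\end{proof}

\section{Ball coverings in hyperbolic background geometry}\label{secH}

We now pass from the total edge length to the circumradius, and then estimate $\tau(R)$.

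\begin{prop}\label{inscribedH}
Inequality \eqref{goal} holds for every tetrahedron $\Delta\subset\HH^3$ inscribed in a sphere of radius at most $R$.
\end{prop}

\begin{proof}
Let $n_1,\dots,n_4$ be the unit vectors pointing from the center of the sphere to the vertices. Then
\[
\sinh(\ell_{ij}/2)\le\tfrac12|n_i-n_j|\sinh R,\qquad\sum_{i<j}|n_i-n_j|^2=16-\Big|\sum_in_i\Big|^2\le16,
\]
and both inequalities are equalities for $\Delta_R$. For $k>0$, the function $t\mapsto\operatorname{arsinh}(k\sqrt t)$ is increasing and concave. By Jensen's inequality, $L/6$ is at most the edge length of $\Delta_R$. It remains to apply Theorem \ref{tetra} and Lemma \ref{monotone}.
\end{proof}

\begin{lemma}\label{tau}
In $\HH^3$, we have $\tau(R)>\tau_\infty$ for all $R>0$, and $\tau(R)\to\tau_\infty$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $u=\tanh R$ and $x=u^2$. Let $\ell$, $\theta$, $\alpha$ and $V$ be the edge length, dihedral angle, solid angle and volume of $\Delta_R$. Put
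\[
b:=\frac{\Vol B_R}\pi=\frac{2u}{1-x}-2R,
\]
so that $\tau(R)=\alpha b/V$. By \eqref{regular}, $\cosh\ell=(3+x)/(3-3x)$ and $\cos\theta=(3+x)/(9-x)$. Differentiating, and using $\alpha\to0$ as $x\to1$, we find
\[
\alpha=\frac{\sqrt2}3\int_x^1\phi(t)\,dt,\qquad\frac{d\ell}{du}=\frac{2\sqrt{2/3}}{(1-x)\sqrt{1-x/3}},
\]
where
\[
\phi(x):=\frac1{(1-x/9)\sqrt{1-x/3}}=\sum_{j\ge0}a_jx^j.
\]
As $u\to1$, we get $\alpha b\to\frac{2\sqrt2}3\phi(1)=\frac{3\sqrt3}4$ and $V\to v_3$. This proves the limit.

The function $K(u):=\alpha b-\tau_\infty V$ therefore tends to $0$ at both ends of $(0,1)$. Since $dV=-\ell\,d\alpha$ and $db/du=4x/(1-x)^2$, we have
\[
K'(u)=\frac{4\sqrt2}3\,x\,\big(\psi(x)-\phi(x)\Lambda(x)\big),
\]
where
\begin{align*}
\psi(x)&:=\frac1{(1-x)^2}\int_x^1\big(\phi(t)-\phi(x)\big)\,dt=\sum_{n\ge0}\psi_nx^n,&\psi_n&=(n+1)\sum_{j>n}\frac{a_j}{j+1},\\
\Lambda(x)&:=\frac{\tau_\infty\ell-2R}{2u}=\sum_{n\ge0}\lambda_nx^n,&\lambda_n&=\frac{\tau_\infty\sqrt{2/3}\,e_n-1}{2n+1}.
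\end{align*}
Here $e_n$ is the $n$-th Taylor coefficient of $(1-x)^{-1}(1-x/3)^{-1/2}$. Thus $e_0=1$ and $e_n\ge7/6$ for $n\ge1$. Since $\tau_\infty\sqrt{2/3}>1.045$, all $\lambda_n$ are positive, and
\[
(2n+1)\lambda_n>0.219\qquad(n\ge1).
\]

The $a_j$ are positive, with $a_0=1$ and $a_2=47/648$. For $j\ge1$, the coefficient of $x^j$ in $(1-x/3)\phi(x)=(1-x/3)^{1/2}(1-x/9)^{-1}$ is at most $9^{-j}-\frac16\,9^{1-j}<0$. Hence $a_j\le a_{j-1}/3$, and for $n\ge1$,
\[
(2n+1)\psi_n\le\frac{(2n+1)(n+1)}{n+2}\cdot\frac32\cdot3^{1-n}a_2\le3a_2<0.218.
\]
So every non-constant Taylor coefficient of $\psi-\phi\Lambda$ is negative, and this function is strictly decreasing on $(0,1)$. As $K$ tends to $0$ at both ends, $K'$ is first positive and then negative. Therefore $K>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainH}]
Combine Proposition \ref{inscribedH} with Section \ref{delaunay} and Lemma \ref{tau}.
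\end{proof}

\begin{proof}[Proof of Corollary \ref{manifold}]
(Closed case.) We may assume that the centers are distinct. Lift them to $\HH^3$, and sum the inequality of Theorem \ref{mainH} over representatives of the $\Gamma$-orbits of Delaunay cells. The volumes add up to $\Vol M$, and the solid angles add up to $4\pi N$.

(Cusped case.) We use the Epstein--Penner decomposition \cite{EP88} associated with the horoballs. It does not change when all horoballs are shrunk by the same distance, so overlaps do not matter. Its cells are ideal polyhedra, and finitely many of them fill $M$. Each cell has a center $o\in\HH^3$. The horoballs at the vertices of the cell are at equal signed distance from $o$, and no other horoball is closer. Since $o$ is covered, it lies in all the horoballs at the vertices.

Let $\Delta$ be an ideal tetrahedron in a triangulation of the cell without new vertices. Apply Proposition \ref{inscribedH} to the four points at distance $R$ from $o$ on the rays toward the vertices of $\Delta$, and let $R\to\infty$. The spheres through $o$ centered at these points converge to horospheres through $o$, and $\Vol B_R/(4\pi\sinh^2R)\to1/2$. In the limit,
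\[
\frac12\sum_{i=1}^4A_i\ge\tau_\infty\Vol\Delta,
\]
where $A_i$ is the area of the triangle that the vertex cone of $\Delta$ cuts from the $i$-th horosphere through $o$. The number $A_i/2$ is the volume of the corresponding sector of the horoball through $o$, and this horoball lies inside the given one. The sectors of the given horoballs tile the quotients $H_k/\Gamma_k$, so summing proves the inequality.

For equality, place a regular ideal tetrahedron in the upper half-space, over an equilateral triangle of side $1$. The midpoints of its vertical edges, the centers of its vertical faces, and its center are at heights $1$, $\sqrt3/2$ and $\sqrt{2/3}$. By convexity, the horoball of height $\sqrt{2/3}$ contains the six barycentric simplices at $\infty$. So the four horoballs through the center cover the tetrahedron, and their sectors have total volume $4\cdot\frac{\sqrt3}4\cdot\frac34=\tau_\infty v_3$. The figure-eight knot complement is a quotient of the honeycomb formed by these tetrahedra.
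\end{proof}

\section{Ball coverings in spherical background geometry}\label{secS}

This section proves \eqref{goal} in $\Sp^3$ for $R\le\pi/4$. Throughout, $\Delta$ is inscribed in a sphere of radius at most $R\le\pi/4$.

Let $\Ex$ denote the average over the standard simplex. Its points are written $y\in\R^4$ or $z\in\R^3$, with non-negative coordinates of sum $1$. Central projection gives
\begin{equation}\label{integrals}
\Vol\Delta=\frac D6\,\Ex\,X^{-2},\qquad\alpha_i=\frac D2\,\Ex\,Z_i^{-3/2},
\end{equation}
where
\[
X:=\Big|\sum_iy_iv_i\Big|^2=y^TGy,\qquad Z_i:=\Big|\sum_{j\ne i}z_j(v_j-G_{ij}v_i)\Big|^2.
\]
Taking the inner product of $\sum y_iv_i$ with the circumcenter shows that
\begin{equation}\label{Xlow}
X\ge\cos^2R\ge\tfrac12.
\end{equation}

Let $c$ be the mean of the six numbers $G_{ij}=\cos\ell_{ij}$, $i<j$. Let $\bar\Delta$ be the regular tetrahedron with $\cos\ell=c$, and mark its data by a bar. At the barycenter, \eqref{Xlow} gives
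\begin{equation}\label{xbar}
x:=\frac{1+3c}4\ge\cos^2R.
\end{equation}
Hence $1/3\le c<1$, and $\bar\Delta$ has circumradius at most $R$.

The matrix $A:=G-\bar G$ has zero diagonal and zero total sum. Let $a_i:=\sum_jA_{ij}$. For $i\ne j$, write
\[
A_{ij}=\tfrac12(a_i+a_j)+B_{ij}.
\]
The first term is the conformal part. The remainder $B$ has zero row sums, so the two parts are orthogonal. Their squared norms are
\[
m:=\frac12\sum_ia_i^2,\qquad n:=\sum_{i<j}B_{ij}^2,\qquad\text{with}\quad m+n=\sum_{i<j}A_{ij}^2.
\]

\begin{lemma}\label{loss}
We have
\[
\frac{\Vol\Delta}D\le\frac{\Vol\bar\Delta}{\bar D}\,(1+0.206\,m+0.069\,n).
\]
\end{lemma}

\begin{proof}
Put $Y:=y^TAy=X-\bar X$ and $g(t):=4(t+1)/t^3$. By \eqref{Xlow},
\[
X^{-2}-\bar X^{-2}+2\bar X^{-3}Y=\frac{\bar X+2X}{\bar X^3X^2}\,Y^2\le g(\bar X)\,Y^2.
\]
By symmetry, $\Ex[\bar X^{-3}Y]$ is a multiple of $\sum A_{ij}=0$. Moreover, $\bar X=(1-\vartheta)x+\vartheta$, where $\vartheta:=(4|y|^2-1)/3\in[0,1]$. Since $g$ is convex and $g(1)=8$,
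\begin{equation}\label{chord}
\Ex X^{-2}\le\Ex\bar X^{-2}+g(x)\,\Ex Y^2-(g(x)-8)\,\Ex[\vartheta Y^2].
\end{equation}

The sum of $A_eA_f$ over ordered pairs of edges is $m+n$ for equal edges, $-2n$ for adjacent edges, and $n-m$ for opposite edges. The moments of the simplex are $\Ex\prod y_i^{k_i}=3!\prod k_i!/(3+\sum k_i)!$. They give
\begin{align*}
\Ex Y^2&=\frac{4(m+n)+2(-2n)+(n-m)}{210}=\frac{3m+n}{210},\\
\Ex[|y|^2Y^2]&=\frac{112(m+n)+52(-2n)+24(n-m)}{210\cdot72}=\frac{11m+4n}{210\cdot9}.
\end{align*}
Hence
\[
\Ex[\vartheta Y^2]=\frac{17m+7n}{210\cdot27}\ge\frac15\,\Ex Y^2.
\]
Also $\Ex\vartheta=1/5$, so Jensen's inequality gives $\Ex\bar X^{-2}\ge25/(4x+1)^2$. Since $g(x)\ge8$, it follows from \eqref{chord} that
\[
\frac{\Ex X^{-2}}{\Ex\bar X^{-2}}\le1+\frac{(4x+1)^2}{25}\cdot\frac{4g(x)+8}5\cdot\frac{3m+n}{210}.
\]
The factor multiplying $(3m+n)/210$ equals
\[
\frac{16}{125}\Big(4+\frac1x\Big)^2\Big(1+\frac1x\Big)+\frac8{125}(4x+1)^2.
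\]
It is convex on $[1/2,1]$, with values $14.4$ and $8$ at the endpoints. As $14.4/210<0.0686$, the lemma follows from \eqref{integrals}.
\end{proof}

\begin{lemma}\label{gain}
We have
\[
\frac{S(\Delta)}D\ge\frac{S(\bar\Delta)}{\bar D}\,(1+0.214\,m+0.080\,n).
\]
\end{lemma}

\begin{proof}
Put $f_i:=\sum_{j\ne i}A_{ij}z_j$ and $z^\perp:=z-\frac13(1,1,1)$. Then
\[
Z_i=\bar Z+\sum_{j,k\ne i}A_{jk}z_jz_k-2cf_i-f_i^2,\qquad\bar Z=(1-c)\big(|z^\perp|^2+\tfrac13+c\big).
\]
By convexity, $Z_i^{-3/2}\ge\bar Z^{-3/2}-\frac32\bar Z^{-5/2}(Z_i-\bar Z)$. We average this inequality and sum over $i$. By symmetry, the terms linear in $A$ contribute a multiple of $\sum A_{jk}=0$. Writing $\widehat\Ex$ for the average with weight $\bar Z^{-3/2}$, we obtain from \eqref{integrals}
\begin{equation}\label{schur}
\frac{S(\Delta)/D}{S(\bar\Delta)/\bar D}\ge1+\frac38\sum_i\widehat\Ex\,\frac{f_i^2}{\bar Z}.
\end{equation}

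This weight corresponds to area on the vertex link of $\bar\Delta$, which is an equilateral spherical triangle of area $\bar\alpha$. The distance $\rho$ from the center of the link satisfies $\sin^2\rho=(1-c)|z^\perp|^2/\bar Z$. Put $\mu:=\widehat\Ex\sin^2\rho$. The symmetry of the triangle gives
\[
\widehat\Ex\,\frac{f_i^2}{\bar Z}=\frac{(1-\mu)\,a_i^2}{3(1-c)(1+3c)}+\frac\mu{2(1-c)}\Big(\sum_jA_{ij}^2-\frac{a_i^2}3\Big).
\]
The right side of \eqref{schur} therefore equals
\begin{equation}\label{gainform}
1+\frac{1+3c\mu}{4(1-c)(1+3c)}\,m+\frac{3\mu}{8(1-c)}\,n.
\end{equation}

It remains to bound $\mu$ from below. The link lies in the hemisphere $\rho<\pi/2$, so $\mu$ is at least the mean of $\sin^2\rho$ over the concentric cap of the same area. That is,
\[
\mu\ge h-h^2/3,\qquad h:=\frac{\bar\alpha}{2\pi}.
\]
Put $t:=1/(1+2c)\le3/5$. By \eqref{regular}, $\bar\alpha=3\arccos\frac{1-t}2-\pi$. This function of $t\in[0,3/5]$ is concave and vanishes at $0$, and at $t=3/5$ it gives $h=0.153\ldots>3/20$. Hence $h\ge t/4$, and
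\[
\mu\ge\frac t4\Big(1-\frac t{12}\Big)\ge\frac{19}{80(1+2c)}.
\]
For $c\ge1/3$, we have
\[
\frac c{1+2c}\ge\frac15,\qquad(1-c)(1+3c)\le\frac43,\qquad(1-c)(1+2c)\le\frac{10}9.
\]
So in \eqref{gainform} the coefficient of $m$ is at least $\frac3{16}\cdot\frac{457}{400}>0.214$, and the coefficient of $n$ is at least $\frac{57}{640}\cdot\frac9{10}>0.080$.
\end{proof}

\begin{prop}\label{inscribedS}
Let $R\le\pi/4$. Inequality \eqref{goal} holds for every tetrahedron $\Delta\subset\Sp^3$ inscribed in a sphere of radius at most $R$. Equality holds only if $\Delta$ is congruent to $\Delta_R$.
\end{prop}

\begin{proof}
By Lemmas \ref{loss} and \ref{gain}, $S(\Delta)/\Vol\Delta\ge S(\bar\Delta)/\Vol\bar\Delta$. The inequality is strict unless $m=n=0$, that is, unless $\Delta$ is regular. Now use \eqref{xbar} and Lemma \ref{monotone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainS}]
The bound in each cell follows from Proposition \ref{inscribedS} and Section \ref{delaunay}. Over all cells, the volumes add up to $2\pi^2$ and the solid angles add up to at most $4\pi N$.
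\end{proof}

\begin{proof}[Proof of Corollary \ref{600}]
The tetrahedron $\Delta_{R_0}$ has edge length $\pi/5$ and dihedral angle $2\pi/5$. It is the cell of the 600-cell, so $S(\Delta_{R_0})=4\pi/5$ and $\Vol\Delta_{R_0}=2\pi^2/600$. The bound of Theorem \ref{mainS} is thus exactly $120$ at $R=R_0$. By Lemma \ref{monotone}, it exceeds $120$ for $R<R_0$. The balls of radius $R_0$ centered at the vertices of the 600-cell cover $\Sp^3$, because the Voronoi vertices are the centers of its cells.

Suppose that $120$ balls of radius $R_0$ cover $\Sp^3$. Then equality holds in Proposition \ref{inscribedS} for every tetrahedron in a triangulation of a Delaunay cell. Each of them is congruent to $\Delta_{R_0}$, so it contains the circumcenter of its cell in its interior. Hence every cell is a single regular tetrahedron. Adjacent cells are then mirror images in their common face, so the Delaunay decomposition is the 600-cell.
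\end{proof}

\end{document}
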